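# The Hawking mass bound in all dimensions and the Riemannian ZAS inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ADM mass of an asymptotically flat manifold with nonnegative scalar curvature is at least the Hawking mass of an outer-minimizing boundary, in every dimension and for any number of boundary components. This was known for connected surfaces in dimension three. We also prove the Riemannian zero area singularity (ZAS) inequality conjectured by Bray and Jauregui, a sharp positive mass theorem under a Willmore bound on the boundary, and two conjectures of Jauregui on the harmonic conformal class.

## 1. Introduction

An *exterior* is a smooth, complete, connected manifold $(M^n,g)$, $n\ge3$, with nonnegative scalar curvature $R$, nonempty compact boundary $\Sigma$, and one asymptotically flat end. Thus $g_{ij}-\delta_{ij}=O_2(|x|^{-\tau})$ for some $\tau>(n-2)/2$, and $R\in L^1$. No assumption is made on the topology of $M$ or $\Sigma$.

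Let $m$ be the ADM mass, $\nu$ the unit normal of $\Sigma$ pointing into $M$, and $H=\operatorname{div}_\Sigma\nu$. With $\omega$ the area of the unit $(n-1)$-sphere, put
$$h=\frac H{n-1},\qquad d\sigma=\frac{dA}{\omega},\qquad |S|=\sigma(S),\qquad \|\cdot\|_q=\|\cdot\|_{L^q(\Sigma,\sigma)}.$$
Let $A$ be the least $\sigma$-area of a hypersurface enclosing $\Sigma$. The boundary is *outer-minimizing* if $|\Sigma|=A$, and *strictly* so if it is the only minimizer. Let $\varphi$ be the harmonic function that vanishes on $\Sigma$ and tends to $1$ at infinity. The capacity is $c=\frac1{n-2}\int_\Sigma\partial_\nu\varphi\,d\sigma$.

### Previous results

For a *minimal* outer-minimizing boundary, the Riemannian Penrose inequality states that $2m\ge|\Sigma|^{(n-2)/(n-1)}$. It is due to Huisken–Ilmanen [HI] ($n=3$, $\Sigma$ connected), Bray [B1] ($n=3$), Bray–Lee [BL] ($n\le7$) and Bi–Zhu [BZ] (all $n$). The recent preprint [O] on the spacetime inequality concerns trapped boundaries, which in our setting means $H\le0$.

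Much less is known when $H>0$. For $n=3$ and $\Sigma$ connected and outer-minimizing, Huisken and Ilmanen proved that $m$ is at least the Hawking mass of $\Sigma$. Miao [M] proved $m\ge(1-\|h\|_2)c$ for $n=3$, $\Sigma$ connected and $H_2(M,\Sigma)=0$. Both proofs apply Gauss–Bonnet to connected level sets. The higher-dimensional results of [MM, HM] require additional pointwise conditions on the boundary.

The ZAS inequality [BJ, B2] bounds the mass from below in the presence of singularities such as that of negative-mass Schwarzschild. Robbins [R] proved it for a single singularity in dimension three. The general case was reduced in [BJ, J1, J2] to conjectures about harmonic conformal changes. Kumar [K] proved one of these, the conformal conjecture, for $n=3$ under the assumption that a certain maximizer is bounded.

### New results

**Theorem 1.** *Let $(M,g)$ be an exterior with outer-minimizing boundary. For every continuous $\rho>0$ on $\Sigma$ with $\|\rho\|_{n-1}\le1$,*
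$$2m\ \ge\ \int_\Sigma\Big(\rho-\frac{h^2}{\rho}\Big)\,d\sigma. \tag{1.1}$$
*In particular, if $r=|\Sigma|^{1/(n-1)}$ is the area radius, the choice $\rho=1/r$ gives*
$$m\ \ge\ \frac{r^{n-2}}2\Big(1-\frac{1}{(n-1)^2\,\omega\, r^{n-3}}\int_\Sigma H^2\,dA\Big). \tag{1.2}$$
*If $\Sigma$ is strictly outer-minimizing, equality holds in (1.1) for some $\rho$ exactly when $M$ is the region outside a centered sphere in a Schwarzschild manifold, whose mass may have any sign.*

The right side of (1.2) is the Hawking mass. For nonminimal boundaries, (1.2) is new when $n\ge4$, and also when $n=3$ and $\Sigma$ is disconnected.

**Theorem 2 (ZAS inequality).** *Every exterior satisfies*
$$m-2c\ \ge\ -\frac{2}{(n-2)^2}\Big(\int_\Sigma(\partial_\nu\varphi)^{\frac{2(n-1)}n}d\sigma\Big)^{\frac n{n-1}}. \tag{1.3}$$
*Equality holds exactly when $\varphi^{4/(n-2)}g$ is a Schwarzschild metric of negative mass.*

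This is the inequality $I_1+I_2\ge0$ of [J1]. Its two sides are the ADM mass and the ZAS mass of $\varphi^{4/(n-2)}g$. The mass $m_{\rm ZAS}$ of general zero area singularities is defined in [BJ] as the supremum of limits of the right side of (1.3) along surfaces converging to the singularities. Applying (1.3) outside these surfaces gives $m\ge m_{\rm ZAS}$ in full generality.

**Theorem 3.** *If an exterior has $W:=\|h_+\|_{n-1}\le1$, then*
$$m\ge(1-W)\,c\qquad\text{and}\qquad 2m\ge\frac{1-W}{1+W}\,A^{\frac{n-2}{n-1}}.$$
*In particular $m\ge0$, and $m=0$ only for the complement of a round ball in $\mathbb R^n$.*

Let $\mathcal H$ be the set of positive harmonic functions that are smooth up to $\Sigma$ and tend to $1$ at infinity. Write $g_u=u^{4/(n-2)}g$. Let $|S|_u$ and $A(u)$ denote area and least enclosing area in $g_u$. Define the *defect* $D(u)=|\Sigma|_u-A(u)$, and put $D=D(1)$.

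Jauregui's area profile $\alpha(A_0)$ is the supremum of $A(u)$ over harmonic $u\to1$ with bounded measurable boundary values $u\ge0$ and $|\Sigma|_u\le A_0$.

**Theorem 4.** *(a) For every $\varepsilon>0$ there is $u\in\mathcal H$ such that $D(u)<\varepsilon$ and every least-area enclosure for $g_u$ is disjoint from $\Sigma$.*

*(b) If $\alpha(A_0)<A_0$, every maximizing sequence $u_i$ for $\alpha(A_0)$ satisfies $\liminf 2m(g_{u_i})\ge\alpha(A_0)^{(n-2)/(n-1)}$.*

Part (a) is the conformal conjecture in the form stated in [J2, K]. Part (b) gives the conjecture of [J1, §8]. Section 8 contains an isoperimetric application. We do not prove Bray's additive conjecture $m\ge m_{\rm BH}+m_{\rm ZAS}$ for manifolds containing both horizons and singularities.

### Method

A fixed-point argument produces a harmonic conformal change that acts essentially only where the *resulting* least-area enclosure touches $\Sigma$. This reduces Theorems 2–4 to known inequalities for horizons. For Theorem 1 we run a discrete flow modelled on Bray's conformal flow [B1], with a Robin condition in place of his Dirichlet condition. Theorem 3 supplies its monotonicity. The flow handles the case $h\le\rho$, and a second use of the fixed point removes that restriction.

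## 2. Preliminaries

Put
$$p=\frac{2(n-1)}{n-2},\qquad p'=\frac{2(n-1)}n,\qquad \theta=\frac2p=1-\frac1{n-1}.$$
Integrals over hypersurfaces are taken with respect to $\sigma$, and over $\Sigma$ if no domain is shown. Hölder's inequality reads
$$\int_E\rho f^\theta\le\|\rho\|_{L^{n-1}(E)}\Big(\int_Ef\Big)^\theta. \tag{2.1}$$

For a function $v$ on $M$ define, on $\Sigma$,
$$\Lambda v=-\tfrac2{n-2}\,\partial_\nu v,\qquad \psi_v=hv-\Lambda v .$$
If $v_1,v_2$ are harmonic and vanish at infinity, then
$$\int v_1\Lambda v_2=\frac2{(n-2)\omega}\int_M\langle\nabla v_1,\nabla v_2\rangle\,dV. \tag{2.2}$$
Set $w=\Lambda(1-\varphi)>0$, so that $\int w=2c$.

For $u\in\mathcal H$, the manifold $(M,g_u)$ is again an exterior, and (see [J1, §§3–4])
$$d\sigma_u=u^pd\sigma,\qquad h_u=u^{1-p}\psi_u,\qquad m(g_u)-m=2c(g_u)-2c=\int\Lambda u=\int w(u-1). \tag{2.3}$$
If $v$ is $g$-harmonic, then $v/u$ is $g_u$-harmonic, and $\psi_{v/u}$ computed in $g_u$ equals $u^{1-p}\psi_v$. Also
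$$W(g_u)=\|(\psi_u)_+/u\|_{n-1},\qquad \|(h_u)_+\|_{L^{p'}(\sigma_u)}=\|(\psi_u)_+\|_{p'}. \tag{2.4}$$

For functions $\rho>0$ and $b\ge0$ on $\Sigma$ put
$$Q(\rho,b)=\int\big(\rho-b^2/\rho\big).$$
Under a conformal change we replace $\rho$ by $u^{2-p}\rho$. This preserves the $L^{n-1}$ norm, and
$$Q_{g_u}\big(u^{2-p}\rho,\ u^{1-p}\beta_+\big)=\int\big(\rho u^2-\beta_+^2/\rho\big). \tag{2.5}$$

We use one result about mass without proof.

**Theorem P** ([B1, BL] for $n\le7$; the preprint [BZ] for all $n$). *An exterior with $h<0$ satisfies $2m\ge A^\theta$ and $m\ge c$.*

Indeed, by the maximum principle the outermost least-area enclosure is disjoint from $\Sigma$. It is therefore a locally minimizing, outer-minimizing horizon, with area $A$ and capacity at least $c$. The two assertions are the Penrose inequality and Bray's mass–capacity inequality for this horizon. For singular horizons these are Theorem 1.2 and §3 of [BZ].

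## 3. Least-area enclosures

Extend $M$ by a small collar across $\Sigma$. An *enclosure* is a bounded set $\Omega$ of finite perimeter containing the collar. Its boundary $S\subset M$ is the support of its perimeter measure, and $S\cap\Sigma$ is its *contact set*. We refer to [Ma] for the standard theory.

Let $\overline{\mathcal H}$ be the set of positive harmonic functions tending to $1$ that are continuous up to $\Sigma$, with the uniform topology. For $u\in\overline{\mathcal H}$ and $0\le\delta\le1$, a *$(u,\delta)$-minimizer* is an enclosure minimizing $|S|_u+\delta\operatorname{vol}_g\Omega$. We record four facts.

**(E1)** Minimizers exist. If $u$ stays between two positive constants, they stay in a fixed compact set, because large coordinate spheres are mean convex. The function $A(u)$ is continuous.

Intersections of $(u,0)$-minimizers are minimizers, so there is an innermost one, $\Omega(u)$. Denote its boundary by $S(u)$ and its contact set by $K(u)$. The contact set of every $(u,0)$-minimizer lies in $K(u)$.

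**(E2)** The area measure of $S(u)$, restricted to $\Sigma$, is $\sigma|_{K(u)}$. If $u_i\to u$ and $\delta_i\to0$, the contact sets of $(u_i,\delta_i)$-minimizers eventually lie in any given neighborhood of $K(u)$.

To see this, compare a minimizer $\Omega$ with $\Omega\cup B_s(y)$. This gives the usual uniform estimate $\operatorname{vol}(B_s(y)\setminus\Omega)\ge c_0s^n$ for $y\in S$ and small $s$. Hence every contact point lies in the essential boundary, which proves the first claim. For the second, the minimizers subconverge in $L^1$ to a $(u,0)$-minimizer. By the same estimate, limits of contact points are contact points.

**(E3)** $A(u)^\theta\le C(1+\|u\|_1)$, with $C$ depending only on $g$.

Indeed, the decay of the Poisson kernel gives $u\le1+C\|u\|_1|x|^{2-n}$ for $|x|\ge r_0$. Use as a competitor the coordinate sphere $|x|^{n-2}=r_0^{n-2}+\|u\|_1$.

**(E4)** For $u\in\mathcal H$ and every enclosure $\Omega$,
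$$|\Sigma|_u\le|S|_u+\frac1\omega\int_{\Omega\cap M}|\nabla u^p|\,dV+D\sup u^p .$$

Indeed, the union of the collar with $\Omega\cap\{u^p>s\}$ has boundary area at least $|\Sigma|-D$. So for almost every $s$,
$$|\Sigma\cap\{u^p>s\}|\le|S\cap\{u^p>s\}|+|\Omega\cap M\cap\{u^p=s\}|+D.$$
Integrate over $0<s<\sup u^p$.

The next lemma lets us work with smooth boundaries throughout. It follows the idea of Gromov's mean-convex smoothing [Gr], also used in [BZ]. Write $S=S(1)$ and $K=K(1)$.

**Lemma 3.1.** *Let $b\ge0$ be continuous on $M$, with $b>h$ on $K$. There are exteriors $M_i\subset\operatorname{int}M$ whose boundaries $\Sigma_i$ lie in a fixed compact set, satisfy $h_{\Sigma_i}<b$, and have area measures converging weakly to that of $S$.*

*Proof. Step 1: a penalized minimizer.* Let $\Omega_\delta$ be a $(1,\delta)$-minimizer, $\delta>0$, with boundary $S_\delta$. Comparison gives $\operatorname{vol}\Omega_\delta\le\operatorname{vol}\Omega(1)$. Hence $\Omega_\delta\to\Omega(1)$ in $L^1$ and $|S_\delta|\to A$ as $\delta\to0$. By (E2), $h<b$ on the contact set for small $\delta$. Fix such a $\delta$.

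Since the obstacle is smooth, $S_\delta$ is almost minimizing. It is therefore regular outside a compact set $Z$, which is empty if $n\le7$. A point at which a ball touches $S_\delta$ from one side is regular, because a minimizing cone in a half-space is a hyperplane. In particular $Z\cap\Sigma=\emptyset$.

The regular part is $C^{1,1}$ ([Ge]; compare [HI, Theorem 1.3]). Off $\Sigma$ it is smooth with constant negative mean curvature. Almost everywhere on the contact set it has the mean curvature of $\Sigma$. So for some $\mu>0$ we have $h_{S_\delta}\le b-2\mu$ almost everywhere, and $h_{S_\delta}\le-2\mu$ off $\Sigma$.

*Step 2: parallel sets.* Let $d=\operatorname{dist}(\cdot,\Omega_\delta)$, and choose neighborhoods $O'\Subset O\Subset\operatorname{int}M$ of $Z$. Nearest points on $S_\delta$ are regular. For small $s$, Riccati comparison along minimizing normal geodesics gives
$$\operatorname{vol}\{s<d<2s\}\le(1+Cs)\,s\,\omega|S_\delta|. \tag{3.1}$$
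It also gives the following on the strip $\{s/2<d<3s\}$.

- Outside $O'$, the function $d$ is $C^{1,1}$ and $\Delta d\le(n-1)(b-\mu)$ almost everywhere.
- At each point of $O$, $d$ has a smooth upper support function $\tilde d$ with $|\nabla\tilde d|\equiv1$, $\nabla^2\tilde d\le(C/s)g$ and $\Delta\tilde d\le-\mu$. For $\tilde d$ take the distance from a small piece of $S_\delta$ at a nearest point, bent slightly into $\Omega_\delta$.

*Step 3: smoothing.* Let $F=-e^{-kd}$. On a hyperplane whose normal makes an angle $\vartheta$ with $\nabla\tilde d$, the trace of $\nabla^2\tilde d-k\,d\tilde d\otimes d\tilde d$ is at most
$$-\mu\cos^2\vartheta+(C/s-k)\sin^2\vartheta.$$
Take $k$ large. Then, on the part of the strip in $O$, the function $F$ is Lipschitz and semiconcave, and the trace of its Hessian on every hyperplane field is at most a negative constant. By semiconcavity this also holds distributionally.

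This property is preserved under averaging. It is also stable under composition with diffeomorphisms $C^2$-close to the identity. To see the latter, write the Hessian as $C_1g-T$ with $T\ge0$. The condition is a strict lower bound for the traces of $T$, and these change only by factors close to $1$.

Let $F_\eta$ be the Riemannian convolution of $F$ at scale $\eta$ [GW]. Locally it is an average of such compositions. So for small $\eta$ its regular level sets have negative mean curvature in $O$. Outside $O'$, $F_\eta\to F$ in $C^1$, and its Hessian is an average of the bounded Hessian of $F$, up to $o(1)$. So the level sets have $h<b$ there too.

*Step 4: area.* The functions $d_\eta=-k^{-1}\log(-F_\eta)$ converge uniformly to $d$, and $|\nabla d_\eta|\le1+o(1)$. By (3.1), the coarea formula and Sard's theorem, some regular level set in $\{s<d<2s\}$ has area at most $(1+Cs+o(1))|S_\delta|$.

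Let $\eta$, $s$ and $\delta$ tend to zero in this order. We obtain smooth enclosures converging to $\Omega(1)$ in $L^1$ and in perimeter, so their area measures converge weakly. Keep only the boundary of the unbounded complementary component. It still has area at least $A$, so the discarded area tends to zero. ∎

**Lemma 3.2.** *Let $\rho>0$ and $b\ge0$ be continuous on $\Sigma$, with $h\le b$ on $K$ and $\|\rho\|_{n-1}<\lambda\le1$. Put $\kappa=\|\rho\|_{L^{n-1}(\Sigma\setminus K)}$. For every $\varepsilon>0$ there are an exterior $M'\subset M$ and smooth functions $\rho'>0$, $b'\ge h'_+$ on its boundary $\Sigma'$ such that $\|\rho'\|_{n-1}<\lambda$, $|\Sigma'|\le A+\varepsilon$, and*
$$Q(\rho',b')\ge\int_K\big(\rho-b^2/\rho\big)+\kappa\,(A-|K|)^\theta-\varepsilon. \tag{3.2}$$
*If $b\le\rho$ on $K$, we may take $b'\le\rho'$.*

*Proof.* Define the constant $\rho_0\ge0$ by $\rho_0^{n-1}(A-|K|)=\kappa^{n-1}$, or put $\rho_0=0$ if $A=|K|$. Extend $\rho$ and $b$ continuously from $K$ to $M$, preserving their signs, and preserving $b\le\rho$ if it holds. Take continuous cutoffs $\zeta_j\downarrow1_K$, and for $\mu>0$ set
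$$\rho^\sharp=\zeta_j\rho+(1-\zeta_j)\rho_0+2\mu,\qquad b^\sharp=\zeta_jb+\mu .$$
Let $j\to\infty$ and then $\mu\to0$. The integral $\int_S(\rho^\sharp-(b^\sharp)^2/\rho^\sharp)$ tends to the sum of the first two terms on the right of (3.2). The $L^{n-1}(S)$ norm of $\rho^\sharp$ tends to a limit at most $\|\rho\|_{n-1}$.

Fix suitable $j$ and $\mu$, and apply Lemma 3.1 with $b^\sharp$. Restrict $\rho^\sharp,b^\sharp$ to $\Sigma_i$ for large $i$, and approximate them uniformly by smooth functions. ∎

The defect of $M'$ is at most $\varepsilon$. Put $B=|\Sigma\setminus K|$, so that $A-|K|=B-D$. By (2.1), $\int_{\Sigma\setminus K}\rho\le\kappa B^\theta$. Hence (3.2) implies
$$Q(\rho',b')\ \ge\ Q(\rho,b)-\big(B^\theta-(B-D)^\theta\big)-\varepsilon\ \ge\ Q(\rho,b)-D^\theta-\varepsilon. \tag{3.3}$$

## 4. A deformation on the contact set

The set $K(u)$ can jump as $u$ varies. We replace its indicator function by a cutoff that depends continuously on $u$.

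**Lemma 4.1.** *For each $\varepsilon\in(0,1)$ there is a continuous map $u\mapsto\chi_u$ from $\overline{\mathcal H}$ to $C^\infty(\Sigma,[0,1])$ such that:*

1. *$\chi_u=1$ on $K(u)$;*
2. *$\int\chi_uu^p\le A(u)+\varepsilon$;*
3. *if $u\ge1$, then $\int\chi_u(u^p-1)\le A(u)-A+\varepsilon$.*

*Proof.* Fix $u_0$. By (E2), $\int_{K(u_0)}u_0^p\le A(u_0)$. If $u_0\ge1$, then also
$$\int_{K(u_0)}(u_0^p-1)\le\int_{S(u_0)}(u_0^p-1)\le A(u_0)-A .$$
So some smooth cutoff equal to $1$ near $K(u_0)$ satisfies (2) and (3) strictly at $u_0$. By (E1) and (E2), the same cutoff satisfies (1)–(3) for all $u$ near $u_0$. (If $u_0\ge1$ fails, it fails nearby too.) The three conditions are convex in the cutoff. Patch the local choices with a partition of unity on the metric space $\overline{\mathcal H}$. ∎

**Proposition 4.2.** *Let $\Theta$ be smooth on $\Sigma\times[1,\infty)$ with $0\le\Theta(y,s)\le\Gamma s$. Let $P\ge0$ and $\varepsilon\in(0,1)$. There is $u\in\mathcal H$ with $1\le u\le L$ and*
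$$\Lambda u=\chi_u\,\Theta(\cdot,u)-P(1-\chi_u)(u-1). \tag{4.1}$$
*The constant $L$ depends only on $g$ and $\Gamma$.*

*Proof.* Let $G\xi$ be the harmonic function vanishing at infinity with $\Lambda G\xi=\xi$. The operator $G$ preserves positivity and is bounded on $L^1(\Sigma)$. It maps $L^q(\Sigma)$ into a Hölder space when $q>n-1$.

Fix $L'>1$. Given $u\in\overline{\mathcal H}$ with $u\ge1$, let $\tilde u$ be the harmonic function tending to $1$ with
$$\Lambda\tilde u+P(1-\chi_u)(\tilde u-1)=\xi:=\chi_u\,\Theta(\cdot,\min(u,L')).$$
The maximum principle gives $1\le\tilde u\le1+G\xi$. So $\tilde u$ and $\Lambda\tilde u$ are bounded independently of $u$. The map $u\mapsto\tilde u$ is therefore continuous with relatively compact image, and Schauder's theorem gives a fixed point $u$.

At this fixed point $\xi\le\Gamma\chi_uu$. Put $Y=\|\chi_uu\|_p$. By Lemma 4.1(2) and (E3),
$$Y^2\le(A(u)+1)^\theta\le C(1+\|u\|_1)\le C(1+\|\xi\|_1)\le C(1+Y).$$
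Thus $Y\le C$. For a fixed $q>\max(p,n-1)$ we then have
$$\|u\|_\infty\le1+C\|\chi_uu\|_q\le1+C\|u\|_\infty^{1-p/q}.$$
Hence $u\le L$, where $L$ is independent of $L'$, $P$ and $\varepsilon$. Taking $L'>L$ removes the truncation. Elliptic regularity makes $u$ smooth. ∎

## 5. Proofs of Theorems 2, 3 and 4

**Lemma 5.1.** *For every exterior there are numbers $a\ge0$ and $X\ge A^\theta$ with*
$$X\le2m+2a,\qquad 2c\le2m+a,\qquad a+\frac{a^2}{2c}\le WX,\qquad a\le\|h_+\|_{p'}\sqrt X .$$

*Proof.* Choose a smooth $\gamma$ with $h_+<\gamma<h_+ +\varepsilon$. Apply Proposition 4.2 with $\Theta=\gamma s$ and $P=0$, so that $\Lambda u=\chi_u\gamma u$. Put $a=\int\Lambda u$ and $X=A(u)^\theta$. Since $u\ge1$, we have $X\ge A^\theta$.

On $K(u)$ we have $\psi_u=(h-\gamma)u<0$. Apply Lemma 3.1 to $g_u$ with $b=0$. It gives an exterior inside $(M,g_u)$ whose boundary has negative mean curvature. Passing to a smaller exterior does not decrease the least enclosing area or the capacity. So Theorem P and (2.3) give the first two inequalities.

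Cauchy–Schwarz in (2.2), applied to $u-1$ and $1-\varphi$, gives $a^2\le2c\int(u-1)\Lambda u$. By Lemma 4.1(2) and Hölder's inequality,
$$a+\frac{a^2}{2c}\le\int u\Lambda u=\int\chi_u\gamma u^2\le\|\gamma\|_{n-1}(A(u)+\varepsilon)^\theta,\qquad a\le\|\gamma\|_{p'}(A(u)+\varepsilon)^{1/p}.$$
Since $u\le L$, both $a$ and $X$ converge along a sequence $\varepsilon\to0$. The limits satisfy all four inequalities. ∎

### Proof of Theorem 3

By Lemma 5.1, $2m+a>0$ and
$$a\,\frac{2m+2a}{2m+a}\le a+\frac{a^2}{2c}\le W(2m+2a).$$
Thus $a\le W(2m+a)$. It follows that
$$2m\ge(1-W)(2m+a),\qquad X\le(1+W)(2m+a).$$
Together with $2m+a\ge2c$ and $X\ge A^\theta$, these give both inequalities.

Suppose $m=0$. We follow the argument of Schoen–Yau [SY]. A conformal change with $\partial_\nu v=0$ preserves $W$. If $R\not\equiv0$, such a change can remove some of the scalar curvature and make the mass negative. So $R\equiv0$.

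Next perturb $g$ to $g+tk$, with $k$ compactly supported in the interior, and restore $R=0$ by a Neumann conformal change. The resulting mass is nonnegative. Its derivative at $t=0$ is a nonzero multiple of $\int_M\langle\operatorname{Ric},k\rangle$. Hence $\operatorname{Ric}=0$.

We finish as in X. Wang's proof [W] of the Willmore inequality. Let $J(y,s)$ be the Jacobian of the normal exponential map of $\Sigma$, set to zero beyond the cut point. The ratio $J/(1+sh_+)^{n-1}$ is nonincreasing in $s$, with limit $j(y)\le1$. Euclidean volume growth gives $\int jh_+^{n-1}=1$.

Since $W\le1$, we get $j=1$ on $\{h>0\}$. There $\Sigma$ is umbilic, the normal rays minimize for all time, and the metric along them is conical. By the Codazzi equation $h$ is locally constant on $\{h>0\}$, so this set is a union of components of $\Sigma$. The truncated cone over one such component is open and closed in $M$, so it equals $M$. An asymptotically flat truncated cone is the complement of a Euclidean ball. ∎

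### Proof of Theorem 2

Lemma 5.1 gives
$$2m\ge X-2\|h_+\|_{p'}\sqrt X\ge-\|h_+\|_{p'}^2 .$$
Apply this to $g_u$ with $u=\varphi+t(1-\varphi)$. Here $m(g_u)=m-2(1-t)c$ and $\psi_u=th+(1-t)w$. Letting $t\downarrow0$ and using (2.4), we obtain
$$2(m-2c)+z^2\ge0,\qquad z:=\|w\|_{p'}. \tag{5.1}$$
This is (1.3).

Suppose equality holds. Let $\eta$ be harmonic, zero at infinity, and equal to $z^{2-p'}w^{p'-1}$ on $\Sigma$. Then $\int w\eta=z^2$ and $\|w/\eta\|_{n-1}=1$.

Let $v$ be harmonic and zero at infinity, with smooth positive boundary values. For small $t\ge0$, the region $\{\varphi\ge tv\}$ is an exterior with potential $\varphi-tv$. At $t=0$ its boundary moves with normal speed $v/\partial_\nu\varphi$. Since $\nabla^2\varphi(\nu,\nu)=-H\partial_\nu\varphi$, the derivatives at $t=0$ are
$$\dot w=\Lambda v-phv,\qquad (d\sigma)^{\displaystyle\cdot}=\frac{phv}{w}\,d\sigma,\qquad 2\dot c=\int wv.$$
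Differentiate (5.1), using $(p'-1)p=p'$ and (2.2):
$$0\le-\int wv+\int\eta\,(\Lambda v-hv)=-\int v\,(w+\psi_\eta).$$
Hence $\psi_\eta\le-w$.

For $u=\varphi+\eta/2\in\mathcal H$ it follows that $\psi_u/u\le w/\eta$ on $\Sigma$. Also $m(g_u)=m-2c+z^2/2=0$. By Theorem 3, $(M,g_u)$ is the complement of a Euclidean ball. Its potential is $\varphi/u$, so $\varphi^{4/(n-2)}g$ is Schwarzschild with negative mass. The converse is a direct computation. ∎

### Proof of Theorem 4

We first show that for every $u_0\in\mathcal H$ and $\varepsilon>0$ there is $v\in\mathcal H$ with
$$v\ge u_0,\qquad K(v)=\emptyset,\qquad D(v)\le D(u_0)+2\varepsilon. \tag{5.2}$$
Replacing $g$ by $g_{u_0}$, we may assume $u_0=1$. Let $v$ solve (4.1) with $\Theta=\gamma s$, where $\gamma>\max h_+$ is constant. Then $h_v<0$ on $K(v)$, so $K(v)=\emptyset$ by the maximum principle.

By (2.3), $\int\Lambda v\ge0$. Integrating (4.1) therefore gives $P\int(1-\chi_v)(v-1)\le\gamma L|\Sigma|$. By Lemma 4.1(3),
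$$D(v)-D\le\int(1-\chi_v)(v^p-1)+\varepsilon\le C/P+\varepsilon,$$
with $C$ independent of $P$. Taking $P$ large proves (5.2).

For (a), take $u_0=\varphi+t(1-\varphi)$ with $t$ small, and note that $D(u_0)\le t^p|\Sigma|$.

For (b), we first reduce to smooth data. Bounded boundary data $f\ge0$ have bounded, positive, lower semicontinuous majorants $f^\sharp$ arbitrarily close in $L^p$. Write $f^\sharp$ as an increasing limit of the boundary values of functions $v_j\in\mathcal H$. The sets $\Omega(v_j)$ subconverge to an enclosure whose boundary satisfies $|S|_{v_k}\le\lim_jA(v_j)$ for every $k$. By monotone convergence, $\lim_j A(v_j)$ is at least the least enclosing area for $f$.

By (2.3), the mass depends continuously on the boundary data in $L^1$. So we may assume
$$u_i\in\mathcal H,\qquad |\Sigma|_{u_i}\le A_0+o(1),\qquad A(u_i)\ge\alpha-o(1),\qquad \alpha:=\alpha(A_0).$$

Choose $v_i\ge u_i$ by (5.2), with $\varepsilon\to0$. Put $G_i=\int(v_i^p-u_i^p)$. Then $A(v_i)\ge\alpha+G_i-o(1)$. For $0<t\le1$, the function $tv_i+(1-t)\varphi$ has boundary area $t^p|\Sigma|_{v_i}$ and least enclosing area at least $t^pA(v_i)$. Using it as a competitor gives
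$$\alpha\ge\frac{A_0\,(\alpha+G_i-o(1))}{A_0+G_i+o(1)} .$$
Since $\alpha<A_0$, this forces $G_i\to0$. Hence $m(g_{v_i})-m(g_{u_i})\to0$.

Finally, $K(v_i)=\emptyset$, so Lemma 3.1 and Theorem P give $2m(g_{v_i})\ge A(v_i)^\theta\ge\alpha^\theta-o(1)$. ∎

## 6. The Robin flow

**Proposition 6.1.** *Let $\rho>0$ and $b$ be continuous on the boundary of an exterior, with $h_+\le b\le\rho$ and $\|\rho\|_{n-1}<1$. Then $2m\ge Q(\rho,b)-D^\theta$.*

*Proof.* Suppose that $E:=Q(\rho,b)-D^\theta-2m>0$. We construct a flow along which $Q-2m$ grows at least like $e^{2T}$ in time $T$, while the mass grows at most like $e^T$. This will contradict Theorem 3.

Fix $\lambda$ with $\|\rho\|_{n-1}<\lambda<1$, and fix $T>0$. Let $N$ be a large integer, $t=T/N$ and $\varepsilon=t^p$, so that $\varepsilon^\theta=t^2$. Constants $C$ below are independent of $N$.

A *state* is an exterior of defect at most $\varepsilon$, together with smooth functions $\rho>0$ and $b$ satisfying $h_+\le b\le\rho$ and $\|\rho\|_{n-1}<\lambda$. By (2.1) and Theorem 3, every state has $m>0$ and
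$$Q\le|\Sigma|^\theta\le\frac{1+\lambda}{1-\lambda}\,2m+t^2. \tag{6.1}$$
We construct states $(M_j,g_j,\rho_j,b_j)$ for $0\le j\le N$, and write $E_j=Q_j-2m_j$. Lemma 3.2 and (3.3) give an initial state with $g_0=g$ and $E_0\ge E-\varepsilon$.

*Step 1: the conformal change.* Consider the $j$-th state and drop the index. Let $\phi$ be the harmonic function tending to $1$ with
$$-\Lambda\phi=(\rho-b)\phi .$$
It exists and satisfies $0<\phi\le1$, because $\rho-b\ge0$. Put $q=\int(\rho-b)\phi$.

Since $\psi_\phi/\phi=h+\rho-b\le\rho$, Theorem 3 applies to $g_\phi$. The mass of $g_\phi$ is $m-q$. Therefore
$$0\le q\le m. \tag{6.2}$$

Set $u=1+t(1-\phi)$. Then $1\le u\le1+t$, and $g_u$ has mass $\hat m=m+tq\le(1+t)m$. Moreover
$$\psi_u\le\beta:=bu-t(\rho-b)\phi\le\rho u .$$
So $\hat\rho=u^{2-p}\rho$ and $\hat b=u^{1-p}\beta_+$ satisfy $(h_u)_+\le\hat b\le\hat\rho$. Direct calculation gives
$$\rho u-\beta=(1+t)(\rho-b),\qquad \rho u+\beta=(1+t)(\rho+b)-2t\rho\phi .$$
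By (2.5), $\hat Q:=Q_{g_u}(\hat\rho,\hat b)\ge(1+t)^2Q-2t(1+t)q$. Using (6.2), we obtain
$$\hat Q-2\hat m\ \ge\ (1+t)^2(Q-2m)+2t(2+t)(m-q)\ \ge\ (1+t)^2(Q-2m). \tag{6.3}$$

*Step 2: moving the boundary.* Apply Lemma 3.2 to $(M_j,g_u,\hat\rho,\hat b)$. This defines the next state, with $g_{j+1}=g_u$. By (3.3), the loss in $Q$ is at most
$$B^\theta-(B-D(u))^\theta+\varepsilon,\qquad B:=|\Sigma\setminus K(u)|_u .$$
We estimate $D(u)$ in two ways.

First, since $u\ge1$ and the old defect is at most $\varepsilon$,
$$B-D(u)=|S(u)\setminus K(u)|_u\ge|\Sigma\setminus K(u)|-\varepsilon\ge(1-pt)B-\varepsilon .$$
Thus $D(u)\le ptB+\varepsilon$.

Second, let $V_j$ be the $g_j$-volume of $M_j\setminus M_{j+1}$. By (2.2),
$$\int_{M_j}|\nabla\phi|^2\,dV=C\int(1-\phi)(\rho-b)\phi\le Cq\le Cm_j\le C.$$
Apply (E4) to the enclosure bounded by $\Sigma_{j+1}$, whose $g_u$-area is at most $A(u)+\varepsilon$. With Cauchy–Schwarz this gives $D(u)\le CtV_j^{1/2}+C\varepsilon$.

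Hence we can write $D(u)=D'+D''$, where $0\le D'\le Ct\min(B,V_j^{1/2})$ and $0\le D''\le C\varepsilon$. If $B>0$, then
$$B^\theta-(B-D(u))^\theta\le B^{\theta-1}D'+(D'')^\theta\le CtV_j^{1/p}+Ct^2 .$$
If $B=0$, the left side vanishes. Combining this with (6.3),
$$E_{j+1}\ge(1+t)^2E_j-C\big(tV_j^{1/p}+t^2\big). \tag{6.4}$$

*Step 3: summing the errors.* We have $g\le g_j\le e^{4T}g$ on $M_j$, and $m_N\le e^Tm_0$. By (6.1), the $g$-area of $\Sigma_N$ is bounded. The isoperimetric inequality of the fixed manifold $(M,g)$ then bounds $\operatorname{vol}_g(M\setminus M_N)$.

The regions $M_j\setminus M_{j+1}$ are disjoint, so $\sum_jV_j\le C$. By Hölder's inequality,
$$\sum_{j<N}\big(tV_j^{1/p}+t^2\big)\le CN^{-1/p}.$$
Thus (6.4) gives $E_N\ge e^{2T}E-o(1)$ as $N\to\infty$. On the other hand, (6.1) gives $E_N\le\frac{1+\lambda}{1-\lambda}\,2e^Tm_0+o(1)$. Hence
$$e^TE\le\frac{1+\lambda}{1-\lambda}\,2m_0$$
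for every $T>0$, where $m_0$ is the original mass. This is impossible. ∎

## 7. Proof of Theorem 1

We prove a more general inequality. For **every** exterior and every continuous $\rho>0$ with $\|\rho\|_{n-1}\le1$,
$$2m\ge\int\big(\rho-h_+^2/\rho\big)-D\max\rho. \tag{7.1}$$
When $D=0$ this implies (1.1). By continuity we may assume $\|\rho\|_{n-1}<1$.

### The inequality

Write $h_+=b+\gamma$, where $b=\min(h_+,\rho)$ and $\gamma=(h-\rho)_+$. Note that $b\gamma=\rho\gamma$. Choose a smooth $\gamma_\varepsilon$ with $\gamma\le\gamma_\varepsilon\le\gamma+\varepsilon$. Apply Proposition 4.2 with
$$\Theta=\gamma_\varepsilon\,(s+1),\qquad P=0.$$
Write $\chi=\chi_u$ and $K=K(u)$ for the resulting $u$. On $K$,
$$\psi_u\le\beta:=bu-\gamma\le\rho u .$$

Apply Lemma 3.2 to $g_u$ with the functions $u^{2-p}\rho$ and $u^{1-p}\beta_+$. Apply Proposition 6.1 to the resulting exterior, and let the tolerance in Lemma 3.2 tend to zero. With $\kappa=\|\rho\|_{L^{n-1}(\Sigma\setminus K)}$, this gives
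$$2m+2\int\Lambda u\ \ge\ \int_K\big(\rho u^2-\beta^2/\rho\big)+\kappa\,\big(A(u)-|K|_u\big)^\theta. \tag{7.2}$$

Put $B=\int_{\Sigma\setminus K}(\chi u^p+1-\chi)$. Lemma 4.1(3) gives $A(u)-|K|_u\ge B-D-\varepsilon$. Since $B\ge|\Sigma\setminus K|$, we also have $\kappa\le B^{1-\theta}\max\rho$. Now $(B-s)_+^\theta\ge B^\theta-B^{\theta-1}s$ for $B>0$ and $s\ge0$. So the last term of (7.2) is at least
$$\kappa B^\theta-(D+\varepsilon)\max\rho .$$
By (2.1) and the concavity of $s\mapsto s^\theta$,
$$\kappa B^\theta\ge\int_{\Sigma\setminus K}\rho\,(\chi u^2+1-\chi).$$
Substitute these bounds into (7.2), using $\chi=1$ on $K$ and $u\le L$:
$$2m\ge\int\Big\{\chi\Big[\rho u^2-\frac{\beta^2}\rho-2\gamma(u+1)\Big]+(1-\chi)\rho\Big\}-D\max\rho-C\varepsilon .$$

Because $b\gamma=\rho\gamma$, the terms linear in $u$ cancel in the square bracket. Since $u\ge1$ and $b\le\rho$, what remains satisfies
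$$\Big(\rho-\frac{b^2}\rho\Big)u^2-2\gamma-\frac{\gamma^2}\rho\ \ge\ \rho-\frac{(b+\gamma)^2}\rho\ =\ \rho-\frac{h_+^2}\rho .$$
Letting $\varepsilon\to0$ proves (7.1).

### The equality case

Suppose $\Sigma$ is strictly outer-minimizing, so that $h\ge0$, and suppose $2m=Q(\rho,h)$. Then $\rho$ maximizes $Q(\cdot,h)$ under the constraint. Hence $\|\rho\|_{n-1}=1$ and $1+h^2/\rho^2=\mu\rho^{n-2}$ for a constant $\mu>0$. By the implicit function theorem, $\rho$ is smooth.

Let $v$ be harmonic and zero at infinity, with arbitrary smooth boundary values, and put $u=1+tv$. Strict minimality implies $\operatorname{vol}(\Omega(u)\cap M)\to0$ as $t\to0$. So (E4) gives $D(u)=o(t)$. Applying (7.1) to $g_u$ and using (2.5),
$$2m+2t\int\Lambda v\ge\int\big(\rho u^2-\psi_u^2/\rho\big)-o(t).$$
This holds for both signs of $t$, with equality at $t=0$. So the first derivatives agree.

Let $\zeta$ be the harmonic function tending to $1$ with boundary values $h/\rho$. Equality of the derivatives reads
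$$\int(1-\zeta)\Lambda v=\int(\rho-h\zeta)\,v.$$
By (2.2), $-\Lambda\zeta=\rho-h\zeta$. Hence $\psi_\zeta=\rho$ and $\int\Lambda\zeta=-2m$.

Put $u_\pm=(1\pm\zeta)/2$. Then
$$u_+\in\mathcal H,\qquad m(g_{u_+})=0,\qquad \psi_{u_\pm}=\pm\rho\,u_\pm.$$
In particular $W(g_{u_+})=1$. By Theorem 3, $(M,g_{u_+})$ is a Euclidean region $\{|x|\ge r_0\}$. Its boundary has $h_{u_+}=u_+^{2-p}\rho=1/r_0$.

The function $f=u_-/u_+$ is harmonic in this Euclidean metric and vanishes at infinity. By the transformation rule for $\psi$, it satisfies $\Lambda f=2f/r_0$ in that metric. Expansion in spherical harmonics shows that $f$ is a multiple of $|x|^{2-n}$. Since $1/u_+=1+f$, the metric $g$ is Schwarzschild outside a centered sphere.

Conversely, these spheres give equality in (1.2) by direct computation. ∎

## 8. An isoperimetric consequence

For $\mu\ge0$ let $r_\mu=(2\mu)^{1/(n-2)}$, and define
$$V_\mu(r)=\omega\int_{r_\mu}^{\max(r,r_\mu)}\frac{s^{n-1}\,ds}{\sqrt{1-2\mu s^{2-n}}} .$$
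This is the Schwarzschild volume between the horizon and the sphere of area radius $r$. It has the expansion $\omega r^n/n+\omega\mu r^2/2+o(r^2)$.

**Corollary 5.** *Let $(M^n,g)$, $3\le n\le7$, be complete and asymptotically flat with one end, without boundary, with $R\ge0$ and mass $m$. There is a constant $C$ such that every bounded region $\Omega$ whose boundary has area radius $r$ satisfies*
$$\operatorname{vol}\Omega\le V_m(r)+C.$$

In particular, Huisken's isoperimetric mass is at most the ADM mass. For $n=3$ that inequality is known; see [JL].

*Proof.* By the positive mass theorem $m\ge0$. Fix $\mu\in(m,m+1)$ and a large coordinate ball. Let $\Omega$ maximize $\operatorname{vol}\Omega-V_\mu(r)$ among subsets of this ball.

Suppose $r>r_\mu$. Large coordinate spheres are mean convex, so maximality implies that $\Omega$ is outer-minimizing with connected complement. Its boundary is $C^{1,1}$, by the regularity theory used in Lemma 3.1. Inward variations give
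$$h\le r^{-1}(1-2\mu r^{2-n})^{1/2}\quad\text{almost everywhere.}$$
Approximate $\partial\Omega$ by smooth hypersurfaces in $C^1$ and $W^{2,2}$. Their defects tend to zero. So (7.1) with constant $\rho$ gives $m\ge\mu$, a contradiction.

Hence $r\le r_{m+1}$. By the isoperimetric inequality, the maximum is then bounded independently of $\mu$ and of the ball. Exhaust $M$ by balls and let $\mu\downarrow m$. ∎
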